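\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\BB}{\mathbb B}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\R}{\mathcal R}
\newcommand{\bD}{\mathbf D}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\hot}{\mathbin{\hat\otimes}}

\begin{document}

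\title[A dimension inequality for families of Galois representations]
{A dimension inequality for families of $p$-adic Galois representations and a
characterization of potentially semi-stable deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dimension of a closed, flat, $p$-adic algebraic substack of the
Emerton--Gee stack is at most half the dimension of the conjugacy class of its Sen
operator. Up to twist, equality characterizes the components of the potentially
semi-stable stacks, of regular or irregular Hodge type. The proof rests on a rigidity
theorem for such substacks of any dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be any prime, $K/\Qp$ an extension of degree $d$, and $E/\Qp$ a large finite
extension with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. Let
$\X$ be the stack over $\Spf\OO$ of \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $K$
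\cite{EG}. Its $\overline{\ZZ}_p$-points are the lattices in continuous representations
$\rho\colon G_K\to\GL_n(\overline{\mathbb Q}_p)$, and the framed deformation rings are
its versal rings.

By a \emph{complete family} we mean a reduced, $\OO$-flat, $p$-adic formal algebraic stack
$\Z$, topologically of finite type, with a finite morphism to $\X$. The main examples are
closed substacks. A point of $\Z$ is a $\overline{\ZZ}_p$-point, and $\dim\Z$ is the
dimension of the special fibre. A representation $\rho$ has a Sen operator $\Theta_\sigma$
for each embedding $\sigma\colon K\to E$. We put
\[
\nu(\rho):=\sum_\sigma\dim(\text{conjugacy class of }\Theta_\sigma),\qquad
\nu(\Z):=\max_{\rho\in\Z}\nu(\rho).
\]

Let $\mathbf w$ be a Hodge type and $\tau$ an inertial type. By Kisin \cite{Ki08} and
Emerton--Gee \cite[\S4.8]{EG}, the potentially semi-stable representations of type
$(\mathbf w,\tau)$ are the points of a closed complete family $\X^{\mathbf w,\tau}$. Each
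of its irreducible components has the dimension of the flag variety of type $\mathbf w$,
which is $\frac12\nu(\X^{\mathbf w,\tau})$. The Breuil--M\'ezard conjecture \cite{BM}
concerns the special fibres of these families. Our main result says which complete
families they are.

\begin{Theorem}\label{main}
Let $\Z$ be an irreducible complete family. Then
\begin{equation}\label{ineq}
\dim\Z\le\tfrac12\nu(\Z).
\end{equation}
If equality holds, then every point of $\Z$ is a twist of a de Rham representation.

Suppose that $\Z$ is a closed substack on which $\det\rho|_{I_K}$ is constant. Then
equality holds if and only if, after enlarging $E$, a twist of $\Z$ by a character is an
irreducible component of some $\X^{\mathbf w,\tau}$.
\end{Theorem}

There is no condition on $p$, $K$, $n$ or the Sen weights. In particular, $\rho$ is a twist
of a de Rham representation if and only if it lies on an irreducible complete family for
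which \eqref{ineq} is an equality.

Let $D_z$ be the $(\varphi,\Gamma)$-module over the Robba ring at a point $z$, and let $t$
be the period of the cyclotomic character. Theorem \ref{main} is deduced from the following
statement, in which the functions $\beta_i$ are determinants of Frobenius.

\begin{Theorem}\label{rigid}
Let $\Z$ be an irreducible complete family of any dimension. After enlarging $E$ and passing
to a finite cover, there are $j\le n$ invertible functions $\beta=(\beta_1,\dots,\beta_j)$
on the generic fibre, with generically independent differentials and the following
property. For very general $b\in(E^\times)^j$, the irreducible constituents of the modules
$D_z[1/t]$ with $\beta(z)=b$ fall into finitely many isomorphism classes.
\end{Theorem}

\begin{Corollary}\label{onepoint}
Let $\Z$ be an irreducible complete family with constant determinant. Suppose that
$D_\rho[1/t]$ is irreducible for one point $\rho$. Then $D_z[1/t]\cong D_\rho[1/t]$ for
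every point $z$. If $\rho$ is de Rham, so is every point. If for each $\sigma$ no two
eigenvalues of $\Theta_\sigma$ on $\rho$ differ by a non-zero integer, then every point is a
lattice in $\rho$.
\end{Corollary}

The work closest to ours starts from a Hodge type and studies the resulting space. For
$n=2$ and $K=\Qp$, Pa\v{s}k\={u}nas \cite{Pa}, Hu--Tan \cite{HT} and, for scalar
semi-simplification, Sander \cite{Sa} determine the special fibres by local methods,
following Kisin's global argument \cite{Ki09}. Emerton and Gee show that $\X_{\mathrm{red}}$
has dimension $dn(n-1)/2$, which gives \eqref{ineq} when the Sen operators are regular.

Our proof is local, and it borrows several ideas. Section 3 combines Langton's algorithm
\cite{La} with Kedlaya's slope theory, used as in \cite{Ki06}. Section 4 follows submodules
through exterior powers, as in \cite{KPX} and \cite{Mi}, and Lemma \ref{liouville} is an
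analogue of the properness theorem of Diao--Liu \cite{DL}. Section 5 is modelled on
finiteness theorems for pseudoconcave spaces \cite{An}. The induction in Section 6 resembles
the one in \cite[Ch.~5]{EG}, and the link with Springer fibres is familiar from \cite{BHS}.

\section{Formalism}

We enlarge $E$ freely. Irreducibility and constituents of modules $D[1/t]$ are always meant
over $\overline E$. The cyclotomic character has Sen weight $1$.

\subsection*{Charts}
For a complete family $\Z$ we fix a smooth surjection $\Spf A\to\Z$ and put
$U:=\Sp A[1/p]$. A function on $U$, or a Zariski closed subset, is \emph{invariant} if its
two pullbacks to the generic fibre of $\Spf A\times_\Z\Spf A$ agree. We call $\Z$
\emph{irreducible} if $U$ is not the union of two proper invariant closed subsets, even
after enlarging $E$. Since the two projections are smooth, an invariant closed subset with
non-empty interior is then all of $U$.

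\subsection*{\'Etale modules}
We write $\bD$ for objects of $\X$, of any rank. Over an $\OO$-algebra topologically of
finite type, $\bD$ descends uniquely to the overconvergent ring \cite{Po}. It therefore
defines a family $D$ over the Robba ring $\R$. In particular $U$ carries a family $D$.

Let $L/E$ be a complete discretely valued field with residue field $k$. The coefficient ring
for $\X(\OO_L)$ is a finite product of complete discrete valuation rings with residue field
$k(\!(T)\!)$. The map $\varphi$ permutes the factors cyclically, and a power of $\varphi$ is
a relative Frobenius lift on each of them in the sense of \cite{Ke}. Morphisms between
overconvergent \'etale modules over $\OO_L$ are overconvergent \cite[Prop.~1.2.7]{Ke}, so
they induce morphisms over the Robba ring.

Modules of rank one come locally from characters $\delta$ of $K^\times$; see
\cite[\S7.2]{EG}, \cite{Ph} and \cite[Thm.~6.2.14]{KPX}. Fix a uniformizer $\varpi_K$. If the
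determinant of a module corresponds to $\delta$, we write $\alpha(\cdot):=\delta(\varpi_K)$.
Its degree is a positive multiple of the valuation of $\alpha$.

\subsection*{Cohomology}
The cohomology of a family $D$ over an affinoid is computed by a perfect complex which
commutes with base change. It satisfies $h^0-h^1+h^2=-d\rk D$, and at each point $H^2(D)$ is
dual to $H^0(D^\vee(1))$ \cite[\S4.4]{KPX}. Base change to a complete field $L$ is also
allowed: on a closed annulus the Herr complex is a bounded complex of projective Banach
modules, so it is homotopy equivalent to this perfect complex.

To \emph{shrink} a polydisc $V$ is to replace it by a smaller one. After shrinking, any
finite list of cohomology modules is free and commutes with base change, and given maps
between them have constant rank. A \emph{subfamily} is a submodule with locally free
quotient. After shrinking, the saturation of the image of a fibrewise injective map is a
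subfamily. Indeed, the cokernel is locally free away from the zeros of $t$, and these form
finitely many orbits under $\varphi$ and $\Gamma$.

\subsection*{Lattices}
We recall the description of modifications along $t=0$ from \cite{Fo}, \cite{Be08}; see also
\cite[\S3]{BHS}. Let $D$ be a family over a polydisc $V$, or over $E[\epsilon]$, with constant
Sen polynomials. The Lie algebra of $\Gamma$ acts through an operator $\nabla$. For each
$\sigma$, completion at a zero of $t$ gives an $\OO(V)[\![t]\!]$-lattice $\Lambda_\sigma$.

Choose representatives $w$ of the Sen weights modulo $\ZZ$. Let $P_{\sigma,w}$ be the
generalized $w$-eigenspace of $\nabla$ on $\Lambda_\sigma[1/t]$, and let $N_\sigma$ be the
endomorphism of $P_\sigma:=\bigoplus_wP_{\sigma,w}$ induced by $\nabla$. The families $D'$
with $D'[1/t]=D[1/t]$ and constant Sen polynomials correspond to $N_\sigma$-stable
filtrations of the $P_\sigma$ by direct summands, via
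\[
\Lambda'_\sigma=\sum_i t^iP_{\sigma,\le i}[\![t]\!].
\]
The Sen operator of $D'$ is $N_\sigma+i$ on $\mathrm{gr}_iP_\sigma$. The module
$\ad D=D^\vee\otimes D$ is de Rham at a point exactly when all $N_\sigma$ are scalar there.
Characters have arbitrary Sen weights, so this says that a twist of $D$ is de Rham.

\subsection*{Very general points}
A property holds \emph{very generally} if it holds outside a countable union of nowhere dense
sets of $E$-points. Let $Y$ be a countable union of affinoids with a map
$\beta\colon Y\to\mathbb A^j$. Then
\begin{equation}\label{sard}
\dim\beta^{-1}(b)\le\dim Y-j\quad\text{for very general }b\in E^j.
\end{equation}
To see this, stratify $Y$ into smooth pieces on which $\beta$ has constant rank. The pieces
of rank less than $j$ map into countably many local analytic subsets of positive codimension.

\section{Properness}

Let $k\supset\FF$ be a field which is complete for a discrete valuation $v$, with ring of
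integers $k^\circ$ and uniformizer $\zeta$. For an \'etale module over $k$ put
$\deg:=v\circ\alpha$. The module is \emph{$v$-semistable} if it has degree $0$ and all its
submodules have degree $\ge0$.

\begin{Lemma}\label{extend}
A $v$-semistable $\bD\in\X(k)$ extends to an object of $\X(k^\circ)$.
\end{Lemma}

\begin{proof}
We suppress the finite product in the coefficient ring from the notation. Slopes are computed
on one factor.

After rescaling a basis vector, the matrix $P$ of $\varphi$ has monomial determinant.
Sufficiently close matrices are $\varphi$-conjugate, and $\SL_n(k[T^{\pm1}])$ is dense in
$\SL_n(k(\!(T)\!))$. So we may assume $P\in\GL_n(k[T^{\pm1}])$. The matrix $G$ of
$\gamma\in\Gamma$ satisfies
\begin{equation}\label{commute}
G=P\varphi(G)\gamma(P)^{-1}.
\end{equation}
Thus its $m$-th coefficient is bounded by a constant times the coefficients of index at most
$m/p+O(1)$. The coefficients grow polynomially, so $G$ converges on the punctured open unit
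disc over $k$. Hence $\bD$ defines a $\varphi$-module $M$ of degree $0$ over the Robba ring of
$k$, with an action of $\Gamma$.

We claim that $M$ is semistable. Otherwise the first step of its Harder--Narasimhan filtration
gives a $(\varphi,\Gamma)$-stable decomposable line of negative degree in an exterior power of
$M$. If $f$ is meromorphic near the boundary and $f(T^p)$ extends meromorphically to
$|T|\ge r$, then $f$ extends to $|T|\ge r^p$. Applying this repeatedly to ratios of
coordinates extends the line to the punctured disc.

Since $k$ is spherically complete, the line has a generator $e$ there, and $P\varphi(e)=ce$
for a unit $c$. Such a unit is a monomial times a unit on the whole disc. Write $|\cdot|_r$
for the Gauss norm at $-\log|T|=r$. We obtain $\log|e|_{pr}\le\log|e|_r+O(1+r)$, so
$\log|e|_r=O(r)$ as $r\to\infty$. Thus $e$ is meromorphic at $0$. It defines a submodule of
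$\bD$ of negative degree, which proves the claim.

By \cite[Thm.~1.7.1]{Ke}, which allows any characteristic, $M$ is \'etale. Use an \'etale basis
to glue our bundle on the open disc to the trivial bundle on a disc around $\infty$. The
resulting bundle on $\mathbb P^1$ is trivial over $\mathbb A^1$. This gives a basis over the
open disc which differs from the \'etale basis by an invertible bounded matrix. In this basis
$P$ has entries in $k^\circ(\!(T)\!)[1/\zeta]$, and so does $G$, by \cite[Prop.~1.2.6]{Ke}.
Intersecting with the \'etale lattice, we may assume $P\in\GL_n(k^\circ(\!(T)\!))$.

For $\gamma$ close to $1$, the matrix $G$ is $T$-adically close to $1$, where the right side of
\eqref{commute} is a contraction. So $G$ is the limit of the iterates of $1$ and has
coefficients in $k^\circ$. The lattice is therefore stable under an open subgroup of $\Gamma$.
The sum of its finitely many translates is the required extension.
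\end{proof}

Now let $\Z$ be a complete family, and let $L/E$ be complete and discretely valued, with
uniformizer $\pi$ and residue field $k$.

\begin{Lemma}\label{modify}
Let $s\in\Z(\OO_L)$ and let $\pi\bD_s\subset\bD_1\subset\bD_s$ be a stable lattice. Then
$\bD_1\cong\bD_{s_1}$ for some $s_1\in\Z(\OO_L)$ at which every invariant function has the
same value as at $s$.
\end{Lemma}

\begin{proof}
In an adapted basis, $\varphi$ and $\Gamma$ act on $\bD_s$ by block matrices
$\left(\begin{smallmatrix}a&b\\ \pi c&e\end{smallmatrix}\right)$. The matrices
$\left(\begin{smallmatrix}a&xb\\ yc&e\end{smallmatrix}\right)$ define a family over
$B=\OO_L\langle x,y\rangle/(xy-\pi)$. It is $\Gm$-equivariant for the weights $(1,-1)$, and
over $\OO_L\langle x^{\pm1}\rangle$ it is equivariantly constant.

The pullback of $\Z$ to $B$ is given by a finite $B$-algebra $B'$ generated by homogeneous
elements, and $s$ gives a graded map $B'\to\OO_L\langle x^{\pm1}\rangle$. Each generator goes
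to a monomial which is integral over $B$, hence lies in $B$. So the family lifts to
$\Spf B\to\Z$. Let $s_1$ be its value at $(x,y)=(\pi,1)$. An invariant function is constant on
the locus $|x|=1$, hence on all of $\Spf B$.
\end{proof}

\begin{Proposition}\label{langton}
Let $s\colon A\to\OO_L$. Suppose that $v(\overline{\alpha(\bD')})\ge0$ for every saturated
submodule $\bD'\subset\bD_s$, with equality for $\bD'=\bD_s$. After a finite unramified
extension of $L$, there is $s'\colon A\to\OO_L$ such that
\begin{enumerate}
\item[(a)] the reduction of $s'$ has values in $k^\circ$,
\item[(b)] $D_{s'}\cong D_s$,
\item[(c)] invariant functions agree at $s$ and $s'$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $\bD_0=\bD_s$. The degree is additive, so $\bD_m/\pi$ has a smallest submodule $F_m$ of
minimal degree. Let $G_m$ be the quotient; all its submodules have degree $\ge0$. Let
$\bD_{m+1}$ be the preimage of $F_m$. There is an exact sequence
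\[
0\to G_m\to\bD_{m+1}/\pi\to F_m\to0.
\]
Hence $\deg F_{m+1}\ge\deg F_m$, and in case of equality $F_{m+1}$ surjects onto $F_m$.

Suppose that $\deg F_m<0$ for all $m$. After shifting the index, all maps $F_{m+1}\to F_m$ are
isomorphisms. Multiplication by $\pi$ then gives $G_m\cong G_{m+1}$, so $\bD_0/\bD_m$ is flat
over $\OO_L/\pi^m$. The kernel of $\bD_0\to\varprojlim\bD_0/\bD_m$ is a saturated submodule
lifting $F_0$. This contradicts the hypothesis, which depends only on $\bD_s[1/p]$.

So some $\bD_m/\pi$ is $v$-semistable. By Lemma \ref{modify}, $\bD_m$ comes from a point
$s_m\in\Z(\OO_L)$. By Lemma \ref{extend} and the finiteness of $\Z\to\X$, the reduction of $s_m$
extends to a point of $\Z(k^\circ)$. After an unramified extension this point lifts to the
chart. By smoothness, the resulting $k$-point of the chart lifts to an $\OO_L$-point $s'$
over $s_m$.
\end{proof}

\section{Submodules}

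Let $D$ be a family over a reduced affinoid $U$, and let $\mathcal T$ be the space of
characters of $K^\times$. For $1\le i\le\rk D$, let $W_i\subset U\times\mathcal T$ consist of
the pairs $(z,\delta)$ such that
\begin{enumerate}
\item[(i)] there is a non-zero map $\R(\delta)\to\wedge^iD_z$ with decomposable image,
\item[(ii)] for each $\sigma$, the Sen weight of $\delta$ is a Sen weight of $\wedge^iD_z$.
\end{enumerate}
The maps in (i), together with $0$, form a closed cone in the kernel of a map of vector
bundles. Projectivizing shows that $W_i$ is closed analytic.

If $(z,\delta)\in W_i$, then $\delta$ is the determinant of a saturated submodule of $D_z$ times
an algebraic character. Conversely, such determinants lie in $W_i$. By the Jordan--H\"older
theorem and (ii), the fibres of $W:=\bigcup_iW_i$ over $U$ have bounded finite cardinality. We
want to show that the components of $W$ of full dimension are finite over $U$.

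\begin{Lemma}\label{liouville}
Let $D$ be a family over a disc with coordinate $u$. Let $a$ be a non-zero function on the disc
and let $f\ge1$. Suppose that for all small $u\in E^\times$ the fibre $D_u$ contains a
$\Gamma$-invariant vector $e\ne0$ with $\varphi^fe=a(u)e$. Then $a(0)\ne0$.
\end{Lemma}

\begin{proof}
Suppose that $a(0)=0$. Replace $f$ by a multiple so that we can work on one connected annulus,
and put $q=p^f$. Choose a small $r>0$ which is not a rational multiple of $\log p$. After
shrinking the disc around $0$, the family is free on $r/q\le-\log|T|\le qr$. The vectors $e$ are
defined there, because they are eigenvectors of the left inverse $\psi^f$ of $\varphi^f$.

Put $h=-\log|a(u)|$ and $\lambda(r')=\log|e|_{r'}$. The function $\lambda$ is convex, and
uniformly in $u$
\[
\lambda(r/q)-\lambda(r)=h+O(1),\qquad\lambda(r)-\lambda(qr)=h+O(1).
\]
Up to $O(1)$, the exponent of the monomial of $e$ which dominates at $r$ therefore lies between
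$h/((q-1)r)$ and $qh/((q-1)r)$.

For $0\le i\le\rk D$ and large $j$, let $e_{i,j}$ be such a vector at $u=\varpi^{j(2q)^i}$,
scaled so that $\lambda(r)=O(1)$. For fixed $j$ the dominant exponents are distinct, so these
vectors are orthogonal over $E$. The bounds on $\lambda$ also show that $e_{i,j}$ is a vector of
Laurent polynomials of degree $O(j)$, up to an error which is exponentially small in $j$ for
$|\cdot|_r$. Up to such an error, $e_{i,j}$ satisfies the differential equation $\nabla e=0$ of
the fibre $D_0$.

Fix a non-principal ultrafilter, along which the following estimates are understood. Consider
sequences $(g_j)$ of rational functions of degree $O(j)$ with $\log|g_j|_r\le O(\sqrt j)$.
Dividing by those with $j^{-1/2}\log|g_j|_r\to-\infty$ gives a field $\Phi$, with derivation
$\partial=T\,d/dT$. Let $c_j$ be the constant term of the Laurent expansion of $g_j$ at $r$. If
$g_j\ne c_j$, the dominant exponent $m$ of $g_j-c_j$ is non-zero and $O(j)$, and
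$|\partial g_j|_r=|m|_p\,|g_j-c_j|_r$. Hence the constants of $\Phi$ are represented by
sequences in $E$.

By truncation, the equation of $D_0$ defines a differential system of rank $\rk D$ over $\Phi$.
The sequences $(e_{i,j})_j$ give $\rk D+1$ solutions which are linearly independent over the
constants. This is impossible.
\end{proof}

\begin{Proposition}\label{finite}
Suppose that $U$ is irreducible of dimension $m$ and that the fibres of $D$ are \'etale. Then
every irreducible component $W'$ of $W_i$ of dimension $m$ is finite over $U$.
\end{Proposition}

\begin{proof}
The Sen weights of $\delta$ are bounded on $W'$. The characters of $\OO_K^\times$ with Sen
weights in a given polydisc form a disjoint union of affinoids, each finite over the polydisc.
So $W'$ is closed in $U'\times\Gm$, where $U'$ is finite over $U$ and the last coordinate is
$a=\delta(\varpi_K)$. Since the fibres are \'etale, $|a|\le1$ on $W'$. Choose a finite map from
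$U$ to the polydisc $\BB^m$. The image of $W'$ in $\BB^m\times\Gm$ is a hypersurface with finite
fibres over $\BB^m$.

On $\BB^m\times\{|\varpi|^l\le|a|\le|\varpi|^{-l}\}$ the hypersurface has an equation $f_l$,
because this space has trivial Picard group \cite{vdP}. A unit on it is a product of a unit on
$\BB^m$, a power of $a$, and a function $1+g$, where $|g|<1$ and $g$ has no constant term in
$a$. We can thus arrange that each $f_{l+1}/f_l$ is of the last kind. Then the $f_l$ converge to
a global equation $f$.

For each $z\in\BB^m(E)$ the function $f(z,\cdot)$ has finitely many zeros, so it is a non-zero
Laurent polynomial. By Baire's theorem $f$ is a Laurent polynomial in $a$. Its zeros satisfy
$|a|\le1$, so its leading coefficient dominates the others and is a unit. Thus $a$ is integral
over $\OO(U)$, and $W'$ is the locus $a\ne0$ in an irreducible closed subset
$\overline W{}'\subset U'\times\mathbb A^1$ which is finite over $U$.

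Suppose that $a$ vanishes at a point of $\overline W{}'$. Choose a map from a disc through that
point on which $a$ is not identically zero. Let $\delta_0$ agree with $\delta$ on $\OO_K^\times$
and be trivial on $\varpi_K$. Then $\wedge^iD\otimes\R(\delta_0^{-1})$ contradicts Lemma
\ref{liouville}.
\end{proof}

Let now $\Z$ be an irreducible complete family. Let $W^{\mathrm{dom}}$ be the union of the
components of $W$ of full dimension over the various components of $U$. It is finite over $U$,
and its formation commutes with smooth pullback. The $A$-algebra generated by small multiples of
its coordinates therefore descends to a complete family which is finite over $\Z$.

We call $\Z$ \emph{split} if $W^{\mathrm{dom}}$ is the union of the graphs of characters
$\delta_1,\dots,\delta_N$ with values in the invariant units. Passing to an irreducible component
of $W^{\mathrm{dom}}$ which is not such a graph produces a new graph. The fibres of $W$ are
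bounded, so \emph{$\Z$ has a split irreducible finite cover}. This cover has the same dimension
and the same representations as points. For split $\Z$ we put $\alpha_l:=\delta_l(\varpi_K)$.

\begin{Lemma}\label{shilov}
Let $\Z$ be split, and let $\beta=(\beta_1,\dots,\beta_j)$ be invariant units with generically
independent differentials. Let $Y\subset U$ be the reduced fibre over a very general $b$. Then
$\beta$ is submersive at a general point of each component of $Y$. If $s\colon A\to\OO_L$ lies
over a Shilov point of $Y$ and $\bD'\subset\bD_s$ is a non-zero saturated submodule, then
$\alpha(\bD')=\alpha_l(s)$ for some $l$.
\end{Lemma}

\begin{proof}
Over a component of $U$ of dimension $m$, the components of the fibre have dimension at least
$m-j$. Apply \eqref{sard} to the locus where $U$ is singular or $\beta$ is not submersive, and to
the components of $W$ outside $W^{\mathrm{dom}}$. Their fibres have dimension less than $m-j$,
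which proves the first claim.

The residue field of a Shilov point of $Y$ has transcendence degree over $\FF$ equal to the
dimension of its component. Such a point is not in the image of a space of smaller dimension.
Hence the $L$-point $(s,\det\bD')$ of $W$ lies in $W^{\mathrm{dom}}$.
\end{proof}

\section{Rigidity}

In this section $\Z$ is irreducible and split, $Y$ is as in Lemma \ref{shilov}, and $B=\OO(Y)$.
By the reduced fibre theorem we may assume that $\overline B=B^\circ/\varpi$ is reduced. The
Shilov points $\eta$ of $Y$ correspond to the components of $\operatorname{Spec}\overline B$.

Let $v$ be a divisorial valuation on the function field of such a component, with completion
$k$. Choose a complete discretely valued extension $L$ of the completed residue field of $\eta$
whose residue field is $k$. This gives a point $s\colon B\to L$. Suppose that Proposition
\ref{langton} applies to it. Then $\beta(s')=b$, so $s'$ is also a point of $Y$. Since $B^\circ$
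is integral over $A$,
\begin{equation}\label{integral}
\text{the reduction of }s'(B^\circ)\text{ lies in }k^\circ.
\end{equation}

\begin{Proposition}\label{constant}
Suppose that all $\alpha_l$ are locally constant on $Y$. Then there is a
$(\varphi,\Gamma)$-module $H$ over $\R_E$ such that every $D_z[1/t]$ with $z\in Y$ is, after
extension of scalars, a quotient of $H^{\oplus n}[1/t]$.
\end{Proposition}

\begin{proof}
Embed the normalization of each component of $\operatorname{Spec}\overline B$ in a normal
projective variety. Let $v_i$ run through the finitely many boundary divisors, with associated
points $s_i\colon B\to L_i$. By Lemma \ref{shilov} the numbers $\alpha(\bD')$ at $s_i$ are
algebraic over $E$. So Proposition \ref{langton} gives points $s_i'$ and isomorphisms
$D_{s_i'}\cong D_{s_i}$.

We view $D$ as a vector bundle on the product of $Y$ with the annuli underlying $\R$. Choose an
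$E$-point $y$ of the latter, close to the boundary, with $t(y)\ne0$. Let $D|_y$ be the
restriction to $Y\times\{y\}$. Put $\mathcal F=(D|_y)^\vee\otimes_BD$, with $\varphi$ and
$\Gamma$ acting on the second factor. We obtain isomorphisms
$G_i\colon\mathcal F_{s_i'}\to\mathcal F_{s_i}$. For an affinoid $I$ in the annuli, define
\[
H(I):=\{f\in\mathcal F(Y\times I): s_i(f)=G_is_i'(f)\text{ for all }i\}.
\]
We claim that $H$ is a coherent sheaf.

Let $S=\OO(I)$. Write $\mathcal F(Y\times I)$ as a summand of $(B\hot S)^m$, and extend $G_i$ by
zero on the complement. Then $H(I)$ is the kernel of the map $\Delta$ whose components are the
$s_i-G_is_i'$ and the projection to the complement.

Choose $c$ such that $\varpi^cG_i$ has entries in $\OO_{L_i}\hot S^\circ$. Modulo
$\varpi^{c+1}$, these entries involve only finitely many elements of $\OO_{L_i}$. Let $\Omega_i$
be the sum of $\varpi^{c+1}\OO_{L_i}$ and the $s_i'(B^\circ)$-module which they generate. Give
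$L_i$ the equivalent norm with unit ball $\varpi^{-c-1}\Omega_i$. Then $G_is_i'$ has operator
norm at most $|\varpi|$.

Since $B^\circ$ is noetherian, the reduction of $\varpi^{-c}\Omega_i\cap\OO_{L_i}$ is finitely
generated over $s_i'(B^\circ)$. By \eqref{integral}, $v_i$ is bounded below on it. Consider the
$f\in B^\circ$ with $\|s_i(f)\|<1$ for all $i$. Their reductions have bounded poles along the
boundary, so they span a finite-dimensional subspace of $\overline B$. Choose a linear map
$\ell\colon B\to E^{m'}$ of norm at most $1$ whose reduction is injective on this subspace.

The map $((s_i),\ell)$ does not decrease norms. As $E$ is discretely valued, it has an
$E$-linear left inverse of norm at most $1$. Extend scalars to $S$ and sum a geometric series to
absorb the $G_is_i'$. This gives continuous $S$-linear maps $Q_1,Q_2$ with
\[
Q_1\Delta+Q_2\ell=1.
\]
Thus $\ell$ identifies $H(I)$ with the set of $x\in S^{mm'}$ satisfying $\Delta Q_2x=0$ and
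$\ell Q_2x=x$. In an orthonormal basis of the target of $\Delta$, this is a system of linear
equations over the noetherian ring $S$. The same system describes $H(I')$ for every affinoid
$I'\subset I$. Since $\OO(I')$ is flat over $S$, the claim follows.

The sheaf $H$ is torsion-free and stable under $\Gamma$. As $\varphi$ is finite flat, we have
$\varphi^*H\cong H$. So $H$ is a $(\varphi,\Gamma)$-module over $\R_E$.

Near $y$, the operator $t^{-1}\nabla$ is a $B$-linear connection on $D$ without singularities.
Since $Y$ is affinoid, parallel transport from $y$ converges on $Y\times I$ for a small disc
$I\ni y$. It is a section $f\in\mathcal F(Y\times I)$ with $f(y)=\mathrm{id}$. Parallel transport
commutes with $\Gamma$-equivariant isomorphisms, so $f\in H(I)$. Hence for each $z$ the evaluation
map $H\otimes_E(D_z|_y)\to D_z$ is surjective at $y$. Its cokernel is a torsion
$(\varphi,\Gamma)$-module, and is therefore killed by a power of $t$.
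\end{proof}

The second consequence of properness is a maximum principle.

\begin{Proposition}\label{maximum}
Let $a_1,\dots,a_c$ be invariant units with generically independent differentials. Suppose that
each $\alpha_l$ is a constant times a monomial $a^{m_l}$, with $m_l\in\ZZ^c$. Let $\xi\in\ZZ^c$
satisfy $\langle m_l,\xi\rangle\ge0$ for all $l$, with equality when $\delta_l=\det D$. Then
$\xi=0$.
\end{Proposition}

\begin{proof}
Otherwise we may assume, after a monomial change of coordinates, that $\xi=(0,\dots,0,1)$. Take
$\beta=(a_1,\dots,a_{c-1})$ and $a=a_c$. By \eqref{sard} we can choose $b$ so that $Y$ is
non-empty and $a$ is non-constant on each of its components. On $Y$, each $\alpha_l$ is a constant
times a non-negative power of $a$, and $\alpha(D)$ is constant.

The function $a^{-1}$ sends the Shilov points of $Y$ to the Gauss points of finitely many closed
discs. Choose $\eta$ whose disc $|X-x_0|\le|\lambda|$ is maximal, taking $x_0=0$ if the disc
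contains $0$. Let $x_1,x_2,\dots$ be centres of the discs disjoint from it. For large $m$ the
invariant function
\[
g=\frac{a^{-1}-x_0}{\lambda}\prod_{i\ge1}\Big(\frac{a^{-1}-x_i}{x_0-x_i}\Big)^m
\]
lies in $B^\circ$, and its reduction $\bar g$ at $\eta$ is transcendental. Choose a divisorial
valuation $v$ with $v(\bar g)<0$.

If $x_0=0$, then $\lambda a$ reduces to $\bar g^{-1}$. Otherwise $x_0a$ reduces to $1$. In both
cases Lemma \ref{shilov} shows that Proposition \ref{langton} applies to $(\eta,v)$. Now
$g(s')=g(s)$ and \eqref{integral} give $v(\bar g)\ge0$, a contradiction.
\end{proof}

\section{Deformations}

A family $D$ of rank $m$ over a polydisc $V$ has a Kodaira--Spencer map
$\KS\colon TV\to H^1(\ad D)$. With generic ranks understood, we put
\[
\mu(D):=\rk\KS-h^0(\ad D),\qquad\df(D):=d\,m(m-1)/2-\mu(D).
\]
We shrink $V$ without further comment.

\begin{Lemma}\label{moduli}
For a complete family $\Z$ there is a polydisc $V$, open in $U$, with $\mu(D|_V)\ge\dim\Z$.
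\end{Lemma}

\begin{proof}
Let $x$ be a closed point of the chart at whose image the special fibre of $\Z$ has dimension
$\dim\Z$. Let $R^\square$ be the framed deformation ring at $x$. It is versal to $\X$, with the
formal completion of $\GL_n$ as groupoid \cite[\S3.6]{EG}. Pulling back to $\Z$ gives a versal ring
$R_x$ which is reduced, $\OO$-flat, finite over $R^\square$, and of dimension $1+n^2+\dim\Z$.

At a general point of a top-dimensional component of its generic fibre, the tangent space injects
into $Z^1(G_K,\ad\rho)$. The coboundaries have dimension $n^2-h^0(\ad\rho)$, so $\mu\ge\dim\Z$
there. The versal rings $R_x$ and $\widehat A_x$ are related by formally smooth maps over $\Z$,
and these do not change $\mu$.
\end{proof}

\begin{Lemma}\label{refine}
Let $D$ have rank $n$ and constant Sen polynomials, and let $\nu$ be the generic value of
$\nu(D_z)$. There is a family $D^\sharp$ over a polydisc $V\times V'$, with $D^\sharp[1/t]=D[1/t]$
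and with constant, pairwise distinct Sen weights at each $\sigma$, such that
\[
\df(D^\sharp)\le\tfrac12\nu-\mu(D).
\]
\end{Lemma}

\begin{proof}
We may assume that the $\Theta_\sigma$ have constant Jordan form. Consider the $N_\sigma$-stable
refinements of the filtrations on the $P_{\sigma,w}$ to complete flags. They form a product of
Springer fibres, of dimension $dn(n-1)/2-\nu/2$ \cite{St}. Let $V'$ be a polydisc of this dimension
in it. Indexing each flag by $1,2,\dots$ defines $D^\sharp$.

An isomorphism between fibres of $D^\sharp$, also over $E[\epsilon]$, respects the coarser
filtrations. So $\ker\KS^\sharp$ maps to $\ker\KS$, and the kernel of this map consists of motions
of the flags induced by $H^0(\ad D)/H^0(\ad D^\sharp)$. Hence $\mu(D^\sharp)\ge\mu(D)+\dim V'$.
\end{proof}

\begin{Lemma}\label{basic}
Let $D$ have constant, pairwise distinct Sen weights at each $\sigma$.
\begin{enumerate}
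\item[(a)] Suppose that $D[1/t]$ is the constant family $S^{\oplus r}$ with $S$ irreducible. Then
$\df(D)\ge r^2$. If $\df(D)=r=1$, then all $N_\sigma$ are scalar, and the image of $\KS$ contains
the deformations $(1+\epsilon X)\Lambda_\sigma$ for all $X\in\End(P_\sigma)$.
\item[(b)] Let $D'\subset D$ be a subfamily with quotient $D''$, and put
$\mathfrak u=D''^\vee\otimes D'$. Then
\[
\df(D)\ge\df(D')+\df(D'')-h^2(\mathfrak u).
\]
If equality holds, then the image of $(\KS',\KS'')$ is the product of the two images, and every
deformation of $D'\subset D$ coming from $H^1(\mathfrak u)$ is induced by a tangent vector.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The family is given by a map from $V$ to the variety of $N_\sigma$-stable complete flags in the
$P_{\sigma,w}$. With $m=\rk D$, this variety has dimension at most $dm(m-1)/2$, with equality only
if all $N_\sigma$ are scalar. We may replace $V$ by its product with a neighbourhood of $1$ in
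$\GL_r$, acting on the flags. The map $\KS$ factors through the differential and kills the orbit
directions, which have dimension $r^2-h^0(\ad D)$. Both claims follow.

(b) Let $\mathfrak p\subset\ad D$ be the stabilizer of $D'$, and put
$\mathfrak l=\mathfrak p/\mathfrak u$. The map $\KS$ factors through a map $\KS_{\mathfrak p}$ to
$H^1(\mathfrak p)$, so $\mu(D)\le\rk\KS_{\mathfrak p}-h^0(\mathfrak p)$. The kernel of
$H^1(\mathfrak p)\to H^1(\mathfrak l)$ is the image of $H^1(\mathfrak u)$. It has rank
$h^1(\mathfrak u)-h^0(\mathfrak u)+h^0(\mathfrak p)-h^0(\mathfrak l)$. Hence
\[
\mu(D)\le\mu(D')+\mu(D'')+h^1(\mathfrak u)-h^0(\mathfrak u),
\]
and equality has the stated consequences. Now apply the Euler characteristic formula.
\end{proof}

We say that two irreducible constituents are in the same \emph{class} if they differ by a Tate
twist.

\begin{Proposition}\label{count}
Let $D$ have constant, pairwise distinct Sen weights at each $\sigma$. Suppose that the constituents
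of $D_z[1/t]$ do not depend on $z$ and fall into $c$ classes. Then $\df(D)\ge c$. If equality holds,
then one of the following is true.
\begin{enumerate}
\item[(i)] $\ad D_z$ is de Rham for all $z$.
\item[(ii)] The constituents are pairwise distinct, and there are classes $C\ne C'$ with the
following property. For very general $z$, a submodule of $D_z[1/t]$ with a constituent in $C'$ has
all constituents of $D_z[1/t]$ which lie in $C$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For irreducible $S$, let $r_S$ be the generic dimension of $\Hom(S,D[1/t])$. Put
$r_C=\max_{S\in C}r_S$ and $f(r)=\max\{1,r(r+1)/2\}$. We show by induction on the rank that
\begin{equation}\label{induct}
\df(D)\ge\sum_Cf(r_C),
\end{equation}
where $C$ runs over the classes which occur.

By Baire's theorem some $r_C$ is positive. Choose $S\in C$ with $r:=r_S=r_C$. Let $D'$ be the
subfamily with $D'[1/t]=S^{\oplus r}$, let $D''=D/D'$, and let $r''$ be the number $r_{S(-1)}$ for
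$D''$. By duality,
\[
h^2(\mathfrak u)=\dim\Hom(D'(-1),D'')\le rr''.
\]
The numbers attached to the other classes do not decrease on passing to $D''$. So \eqref{induct}
follows from Lemma \ref{basic} and
\[
r^2-rr''+\frac{r''(r''+1)}2-\frac{r(r+1)}2=\frac{(r-r'')(r-r''-1)}2\ge0.
\]

Now suppose that $\df(D)=c$. Then $r=1$. If $C$ does not occur in $D''$, then
$h^2(\mathfrak u)=0$ and $\df(D'')=c-1$. If it does occur, then
$f(r'')\le h^2(\mathfrak u)\le r''$, so $r''=h^2(\mathfrak u)=1$ and $\df(D'')=c$. In both cases
equality holds in both parts of Lemma \ref{basic}. We repeat the argument with $D''$, choosing
$S(-1)$ next in the second case.

This gives a filtration with graded pieces $S_1,\dots,S_m$. The $S_i[1/t]$ are constant, irreducible
and pairwise distinct. Each class occupies consecutive places, in the order $S,S(-1),\dots$. On each
$S_i$ the operators $N_\sigma$ are scalar.

Let $D_{>i}$ be the quotient of $D$ with pieces $S_{i+1},\dots,S_m$. Let $\mathcal E_i$ be the
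subquotient with pieces $S_i,S_{i+1}$, and put $\mathfrak u_i=S_{i+1}^\vee\otimes S_i$. Call $i$
\emph{positive} if all Sen weights of $\mathfrak u_i$ are positive integers. We make two
observations.

\emph{If $S_i$ and $S_{i+1}$ are in the same class, then $i$ is positive and
$h^2(\mathfrak u_i)=1$.} There is a family of non-zero maps
$\phi\colon S_i(-1)\to S_{i+1}\subset D_{>i}$. At a very general point, $\phi$ is unique up to
scalars even after inverting $t$. By Lemma \ref{basic}, some tangent vector deforms $D_{>i}$
trivially and moves the lattice $\Lambda_\sigma$ of $S_i(-1)$ to $(1+\epsilon X)\Lambda_\sigma$, for
any given $X$. Since $\phi$ extends along this vector, it maps $X\Lambda_\sigma$ into the lattice of
$S_{i+1}$. All weights of $\End(P_\sigma)\Lambda_\sigma$ equal the least weight of $S_i(-1)$. So the
weights of $S_{i+1}$ are at most this weight, and $i$ is positive.

\emph{Either $\mathcal E_i[1/t]$ is very generally non-split, or $i$ is positive and
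$h^2(\mathfrak u_i)=0$.} Suppose that the first alternative fails. By Baire's theorem,
$\mathcal E_i[1/t]$ is then a constant split family. We have $h^2(D_{>i+1}^\vee\otimes S_i)=0$, so
every $\theta\in H^1(\mathfrak u_i)$ lifts to $H^1(D_{>i}^\vee\otimes S_i)$. By Lemma
\ref{basic}(b), some tangent vector deforms $\mathcal E_i$ by $\theta$. Hence $\theta$ vanishes in
$H^1(\mathfrak u_i[1/t])$. It follows that
\[
d\rk\mathfrak u_i+h^2(\mathfrak u_i)\le h^1(\mathfrak u_i)\le
h^0(\mathfrak u_i[1/t]/\mathfrak u_i).
\]
The right side is at most the number of Sen weights of $\mathfrak u_i$ which are positive integers.
This gives the second alternative.

If every $i$ is positive, the filtration of $P_\sigma$ by the $S_i$ is split by the filtration which
defines the lattice. Both are $N_\sigma$-stable, and all weights are congruent modulo $\ZZ$. So
$N_\sigma$ is scalar and (i) holds.

Otherwise take a non-positive $i$. Let $C$ and $C'$ be the classes of $S_i$ and $S_{i+1}$; they are
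distinct. Very generally, $\mathcal E_i[1/t]$ is non-split, and so are the corresponding extensions
within each class. If $\mathcal E_j[1/t]$ is non-split, a submodule with constituent $S_{j+1}$ also
has constituent $S_j$. This gives (ii).
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{rigid}]
We may assume that $\Z$ is split. Take $V$ as in Lemma \ref{moduli}. Allowing $V$ to shrink and $E$ to
grow, choose a filtration of $D|_V$ by subfamilies of maximal length, with graded pieces
$S_1,\dots,S_m$.

Each $S_i$ is very generally irreducible. Otherwise, by \eqref{sard}, one of its spaces $W_{i'}$ with
$i'<\rk S_i$ has a component of dimension $\dim V$. By generic smoothness the cone of decomposable
maps then has a non-zero local section. This defines a proper subfamily of $S_i$, contradicting
maximality.

The determinant of each step of the filtration is one of the $\delta_l$. So the functions
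$\alpha(S_i)$ extend to invariant units. Choose among them a maximal set $\beta_1,\dots,\beta_j$ with
independent differentials. Shrink $V$ so that $\beta$ is submersive and the ranks defining $\mu$ are
constant.

Consider the countably many multiplicative relations among the $\delta_l$, the $\det S_i$, the
algebraic characters and the cyclotomic character. Call $z\in V$ \emph{good} if all $S_{i,z}[1/t]$
are irreducible and every such relation which holds at $z$ holds on $V$. Very general points are good.

At a good point, $\delta_l(z)$ comes from a submodule of $D_z$ whose constituents are indexed by a set
$J_l\subset\{1,\dots,m\}$. Therefore
\begin{equation}\label{monomial}
\alpha_l=\mathrm{const}\cdot\prod_{i\in J_l}\alpha(S_i)
\end{equation}
on $V$, and by irreducibility on $U$. In particular
$d\alpha_l\wedge d\beta_1\wedge\dots\wedge d\beta_j$ vanishes on $V$, hence on the smooth locus of
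$U$. By Lemma \ref{shilov}, $\alpha_l$ is locally constant on a very general fibre of $\beta$. Now
Proposition \ref{constant} applies.
\end{proof}

We keep this notation. Let $z_0\in V(E)$ be very general, so that $z_0$ is good and Theorem
\ref{rigid} holds for $b=\beta(z_0)$. Let $V_b$ be a polydisc around $z_0$ in the fibre. By Theorem
\ref{rigid} and Baire's theorem, for each $i$ there is one irreducible module $S$ with
$\Hom(S,S_{i,z})\ne0$ on a Zariski dense subset of $V_b$. This then holds on all of $V_b$. Looking at
$z_0$ shows that $\rk S=\rk S_i$. Therefore
\begin{equation}\label{same}
S_{i,z}[1/t]\cong S_{i,z_0}[1/t]\quad\text{for all }z\in V_b.
\end{equation}
In particular, very general points of $V_b$ are good.

\begin{proof}[Proof of Corollary \ref{onepoint}]
Suppose that $m>1$. Then some $W_i$ with $i<n$ has a component of full dimension. By Proposition
\ref{finite}, the union of these components has closed invariant image in $U$. This image is all of
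$U$, contrary to the hypothesis on $\rho$. So $m=1$, and $j=0$ because the determinant is constant.

The invariant closed condition $\Hom(S,D_z)\ne0$ holds on $V_b$, which is open in $U$. It thus holds
everywhere, which proves the first claim. The Sen polynomials take countably many values, so they are
constant. The remaining claims follow from the description of lattices in Section 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be the number of classes of constituents at $z_0$. Since $z_0$ is good, the functions
$\alpha(S_i)$ within one class $C$ are constant multiples of a single invariant unit $a_C$. Hence
$j\le c$.

By \eqref{same} the Sen polynomials are constant on $V_b$. Apply Lemma \ref{refine} to $D|_{V_b}$ and
Proposition \ref{count} to $D^\sharp$. Since $\mu(D|_{V_b})\ge\mu(D|_V)-j\ge\dim\Z-j$, we get
\[
c\le\df(D^\sharp)\le\tfrac12\nu(\Z)-\dim\Z+j\le\tfrac12\nu(\Z)-\dim\Z+c.
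\]
This proves \eqref{ineq}.

Suppose that equality holds. Then $\df(D^\sharp)=c=j$, so the $a_C$ have independent differentials.
Assume that $D^\sharp$ satisfies Proposition \ref{count}(ii). Let $|C|$ and $|C'|$ be the numbers of
constituents in the two classes. Define $\xi$ by $\xi_C=|C'|$ and $\xi_{C'}=-|C|$, with all other
coordinates zero. Choose the sets $J_l$ in \eqref{monomial} at a good point where (ii) holds. Then
\[
\langle m_l,\xi\rangle=|C'|\,|J_l\cap C|-|C|\,|J_l\cap C'|\ge0,
\]
with equality for $\det D$. This contradicts Proposition \ref{maximum}. So $\ad D$ is de Rham on a
polydisc in $V_b$.

Fix Sen polynomials for $\ad D$ with integer roots in $[-h,h]$. Then $\ad D_z$ is de Rham if and only
if $\prod_{i=-h}^{3h}(\nabla-i)$ kills its lattices modulo $t^{2h+1}$. The de Rham locus of $\ad D$ is
therefore a countable union of invariant Zariski closed subsets. One of them contains $V_b$, and hence
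$z_0$. As $z_0$ was very general, one of them contains $V$, and so equals $U$. Thus every point of
$\Z$ is a twist of a de Rham representation, and the differences of the Sen weights are constant.

Finally, let the original family $\Z$ be closed, with $\det\rho|_{I_K}$ constant. The Sen weights are
then constant, so one character twists all points to de Rham representations of one Hodge type
$\mathbf w$. These are potentially semi-stable \cite{Be02}. There are countably many inertial types,
so by Baire's theorem and irreducibility all points lie on one $\X^{\mathbf w,\tau}$. Since $\Z$ is
reduced and flat, its twist is a closed substack of $\X^{\mathbf w,\tau}$. Both have dimension
$\frac12\nu(\Z)$, so the twist is an irreducible component. The converse is the dimension formula
recalled in the introduction.
\end{proof}

\begin{Remark}
The equality statement has no analogue for a single deformation ring. Let $K=\Qp$ and let
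$\bar\rho$ be a generic non-split extension of two characters. Its reducible lifts with prescribed
characters on inertia form a family of the same dimension as a regular potentially semi-stable
deformation space, whatever their Sen weights. The proof uses closedness in the whole of $\X$, through
Proposition \ref{langton}. We do not classify the complete families for which \eqref{ineq} is strict;
for them Theorem \ref{rigid} is a necessary condition.
\end{Remark}

\begin{thebibliography}{KPX}

\bibitem[An]{An} A. Andreotti, \emph{Th\'eor\`emes de d\'ependance alg\'ebrique sur les espaces
complexes pseudo-concaves}, Bull. Soc. Math. France 91 (1963).

\bibitem[Be02]{Be02} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations
diff\'erentielles}, Invent. Math. 148 (2002).

\bibitem[Be08]{Be08} L. Berger, \emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations
$p$-adiques et $B$-paires}, Algebra Number Theory 2 (2008).

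\bibitem[BHS]{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{A local model for the trianguline variety
and applications}, Publ. Math. IH\'ES 130 (2019).

\bibitem[BM]{BM} C. Breuil, A. M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de
$\GL_2(\ZZ_p)$ et de $\mathrm{Gal}(\overline{\mathbb Q}_p/\Qp)$ en $\ell=p$}, Duke Math. J. 115
(2002).

\bibitem[DL]{DL} H. Diao, R. Liu, \emph{The eigencurve is proper}, Duke Math. J. 165 (2016).

\bibitem[EG]{EG} M. Emerton, T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the
existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.

\bibitem[Fo]{Fo} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes
$p$-adiques}, Ast\'erisque 295 (2004).

\bibitem[HT]{HT} Y. Hu, F. Tan, \emph{The Breuil--M\'ezard conjecture for non-scalar split residual
representations}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

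\bibitem[Ke]{Ke} K. Kedlaya, \emph{Slope filtrations for relative Frobenius}, Ast\'erisque 319 (2008).

\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of
$(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Ki06]{Ki06} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in: Algebraic
geometry and number theory, Progr. Math. 253, 2006.

\bibitem[Ki08]{Ki08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21
(2008).

\bibitem[Ki09]{Ki09} M. Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc.
22 (2009).

\bibitem[La]{La} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic
varieties}, Ann. of Math. 101 (1975).

\bibitem[Mi]{Mi} Y. Mikami, \emph{Geometric properties of the analytic Emerton--Gee stack},
arXiv:2610.38115.

\bibitem[Pa]{Pa} V. Pa\v{s}k\={u}nas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164
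(2015).

\bibitem[Ph]{Ph} D. Pham, \emph{The Emerton--Gee stack of rank one $(\varphi,\Gamma)$-modules}, Doc.
Math. 29 (2024).

\bibitem[Po]{Po} G. Porat, \emph{Overconvergence of \'etale $(\varphi,\Gamma)$-modules in families},
arXiv:2209.05050.

\bibitem[Sa]{Sa} F. Sander, \emph{A local proof of the Breuil--M\'ezard conjecture in the scalar
semi-simplification case}, arXiv preprint, 2015.

\bibitem[St]{St} R. Steinberg, \emph{On the desingularization of the unipotent variety}, Invent. Math.
36 (1976).

\bibitem[vdP]{vdP} M. van der Put, \emph{Cohomology on affinoid spaces}, Compositio Math. 45 (1982).

\end{thebibliography}

\end{document}
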